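\documentclass[letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tw}{\widetilde{\omega}}

\title[Arbitrarily large area for every metric]{Existence of minimal hypersurfaces with arbitrarily large area for every metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

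\begin{document}

\begin{abstract}
We prove that every closed Riemannian manifold of dimension between $3$ and $7$ contains connected closed embedded minimal hypersurfaces of arbitrarily large area. Stevens and Sun proved this except for metrics that carry a Cantor set of non-monotonic minimal hypersurfaces. We show that such a hypersurface is never an obstruction: it is always a limit of connected minimal hypersurfaces whose areas diverge. The proof compares a new upper bound for Song's cylindrical widths with a quantization estimate for the area of minimal hypersurfaces in a thin slab.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By Song's solution \cite{So} of Yau's conjecture, a closed Riemannian manifold of dimension between $3$ and $7$ contains infinitely many minimal hypersurfaces. That theorem leaves open whether the areas of the connected ones can all stay below a fixed bound. We show that they cannot. In this paper, metrics are smooth, $3\le n+1\le 7$, and minimal hypersurfaces are smooth, closed and embedded.

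\begin{theorem}\label{thm:main}
Every closed Riemannian manifold $(M^{n+1},g)$ with $3\le n+1\le 7$ contains connected minimal hypersurfaces of arbitrarily large area.
\end{theorem}

Stevens and Sun \cite{SS} obtained this conclusion for analytic metrics. For smooth metrics they isolated one possible obstruction, described by the following notion.

\begin{definition}[{\cite[Definition 1.3]{SS}}]\label{def:nm}
A connected two-sided minimal hypersurface $\Sigma$ is \emph{monotonic} if some tubular neighborhood has a smooth product foliation $\{\Sigma_t\}_{|t|\le\tau}$ with $\Sigma_0=\Sigma$ such that
\begin{itemize}
\item each leaf is minimal or has nowhere vanishing mean curvature, and
\item $\area(\Sigma_t)$ is weakly monotone on each of $[-\tau,0]$ and $[0,\tau]$.
\end{itemize}
Otherwise $\Sigma$ is \emph{non-monotonic}. For a one-sided hypersurface, these terms refer to its two-sided double cover.
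\end{definition}

The main theorem of \cite{SS} says that a counterexample to Theorem \ref{thm:main} would contain a Cantor set of non-monotonic minimal hypersurfaces. Metrics with such a Cantor set exist, so the obstruction cannot be removed by ruling it out. We show instead that a single non-monotonic hypersurface produces large area nearby. Here $|\Gamma|$ denotes the varifold of $\Gamma$.

\begin{theorem}\label{thm:local}
Let $\Sigma$ be a non-monotonic minimal hypersurface in $(M^{n+1},g)$, with $3\le n+1\le 7$. There are connected two-sided minimal hypersurfaces $\Gamma_j$, disjoint from $\Sigma$, such that
\begin{enumerate}
\item $\area(\Gamma_j)\to\infty$;
\item $\Gamma_j\to\Sigma$ in Hausdorff distance, and $|\Gamma_j|/\area(\Gamma_j)\to|\Sigma|/\area(\Sigma)$ as varifolds;
\item $\ind(\Gamma_j)\to\infty$, if $n+1=3$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:local} is the new part of this paper. Together with the results of \cite{SS}, it implies Theorem \ref{thm:main}.

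\subsection*{Min-max theory}
The theory of Almgren and Pitts \cite{Pi}, with the regularity theorem of Schoen--Simon \cite{ScS}, gives one minimal hypersurface. Marques--Neves \cite{MN} obtained infinitely many under the Frankel property, using the estimates of Gromov \cite{Gr} and Guth \cite{Gu} for the $p$-widths. Irie--Marques--Neves \cite{IMN} treated generic metrics by means of the Weyl law \cite{LMN}. Song \cite{So} treated all metrics by introducing the widths of manifolds with cylindrical ends.

The widths tend to infinity, but a width may be realized by many components, each with a multiplicity. Zhou \cite{Zh} proved that the multiplicities can be taken to be one for bumpy metrics; see \cite{SWZ} for manifolds with boundary. For general metrics, higher multiplicity does occur, as shown by Wang--Zhou \cite{WZ}.

\subsection*{Large area minimal hypersurfaces}
For bumpy metrics, Theorem \ref{thm:main} is due to Chodosh--Mantoulidis \cite{ChM}, and Li \cite{Li} showed that the area and the index can be made large simultaneously. For generic metrics, Song--Zhou \cite{SZ} found minimal hypersurfaces of large area and index that concentrate along any given two-sided stable one. Theorem \ref{thm:local} gives a similar concentration along certain degenerate hypersurfaces, with no perturbation of the metric.

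The following consequence was proved in \cite{SS} for metrics that are analytic or admit a foliation by closed minimal surfaces.

\begin{corollary}\label{cor:psc}
Every closed three-manifold of positive scalar curvature contains connected minimal surfaces whose areas and indices both tend to infinity.
\end{corollary}

We also answer the question raised in \cite[Remark B.3]{SS}.

\begin{corollary}\label{cor:example}
For $2\le n\le 6$, in the warped products $\Sigma^n\times S^1$ of \cite[Proposition B.1]{SS}, every neighborhood of every slice in the Cantor set contains connected minimal hypersurfaces of arbitrarily large area.
\end{corollary}

We do not prove that area and index can be made large simultaneously for every metric. To our knowledge that question remains open.

\subsection*{Outline of proof}
Suppose that the connected minimal hypersurfaces near a non-monotonic $\Sigma$ have bounded area. Close to $\Sigma$ there are slabs $U=\Sigma\times[a,b]$ with contracting minimal boundary. Let $A$ be the larger of the two boundary areas, and let $A+\delta$ be the largest area of a leaf in $U$. If some slab is a weak core in the sense of \cite{SS}, their results give a contradiction. Otherwise we argue in three steps.

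\subsubsection*{Choice of slab}
The area of the leaves is a smooth function, so its critical values have many gaps. This lets us choose $U$ with $\delta$ small and with every interior minimal leaf of area at least $A+\delta^{1.03}$.

\subsubsection*{Quantization of area}
Any connected minimal hypersurface of bounded area in $U$ has the area of an integer multiple of a minimal leaf, up to an error $O(\delta^{1.08})$. No bound on its index is needed. For $p\approx A/(2\delta)$, this forces the cylindrical $p$-width of $U$ to exceed $pA$ by at least a constant times $\delta^{0.03}$.

\subsubsection*{A sweepout with a hole}
For the same $p$, we construct a $p$-sweepout of mass at most $pA+O(\delta^{1/6})$, which is a contradiction. We start from $p$ parallel leaves. When many of them lie near $U$, we open one hole through all of those at once, and fill it with a piece of an algebraic hypersurface of low degree.

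\smallskip
Several ideas come from earlier work. Playing the growth of cylindrical widths against the possible values of area is Song's strategy \cite{So}. Polynomial sweepouts go back to Gromov and Guth \cite{Gr,Gu}, and opening a neck to lower the mass of a sweepout is the idea of the catenoid estimate \cite{KMN}. The first variation computations in Section \ref{S:thin} are related to the quantitative constancy theorem of \cite{SZ}, and our use of singular integrals there is in the spirit of Allard \cite{Al}. The gaps between critical values are a simple case of Yomdin's quantitative Sard theorem \cite{Yo}.

\subsection*{Organization of the paper}
Section \ref{S:prelim} fixes notation and states the min-max results we use. Section \ref{S:thin} proves the quantization of area, and Section \ref{S:width} proves the width estimate. Section \ref{S:nm} chooses the slab and proves the two theorems. The corollaries are proved in Section \ref{S:app}, and two auxiliary lemmas in the appendices.

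\section{Preliminaries}\label{S:prelim}

\subsection{Minimal hypersurfaces}
The mean curvature with respect to a unit normal $\nu$ is $H=\Div\nu$, and the mean curvature vector is $-H\nu$. A two-sided minimal hypersurface $\Gamma$ is \emph{contracting on a side} if a half-neighborhood on that side has a product foliation, starting at $\Gamma$, whose other leaves have nowhere vanishing mean curvature vector pointing towards $\Gamma$. The same definition applies to a minimal boundary.

\begin{remark}\label{rmk:mp}
Suppose that a side of $\Gamma$ is foliated by leaves $\Gamma_s$, $s\ge0$, whose mean curvature vectors vanish or point away from $\Gamma=\Gamma_0$. Then $\Gamma$ is not contracting on that side. Indeed, take a nearby leaf $L\neq\Gamma$ of a contracting foliation, and a point of $L$ where $s$ is smallest. With normals pointing away from $\Gamma$, comparison at that point gives $0<H_L\le H_{\Gamma_s}\le0$.

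In particular, an unstable $\Gamma$ is not contracting on either side. To see this, use the graphs of small multiples of its first Jacobi eigenfunction.
\end{remark}

\begin{definition}\label{def:collar}
Let $\Sigma^n$ be closed and connected, and let $0<\tau<1$. Give $\Sigma\times[-\tau,\tau]$ a smooth metric
\[
g=\phi^2\,dt^2+g_t,
\]
where $\phi=\phi(x,t)>0$ and each $g_t$ is a metric on $\Sigma$. Write $\Sigma_t=\Sigma\times\{t\}$ and $f(t)=\area(\Sigma_t)$, and let $d\mu_t=J_t\,d\mu_0$ be the volume measure of $g_t$. We call this manifold a \emph{collar} if
\begin{enumerate}
\item[(C1)] $\partial_t\log J_t=f'(t)\,w$ for a smooth positive function $w=w(x,t)$;
\item[(C2)] $\Sigma_0$ is minimal, and every minimal graph $\{t=u(x)\}$ with $\|u\|_{C^3}$ sufficiently small is a leaf.
\end{enumerate}
The collar is \emph{oscillating} if $f'$ takes both signs on $(0,\eta)$ for every $\eta\in(0,\tau)$.
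\end{definition}

Since $\partial_t\log J_t=\phi H_{\Sigma_t}$, condition (C1) shows that $H_{\Sigma_t}$ has the sign of $f'(t)$ at every point. In particular, the minimal leaves correspond to the critical points of $f$.

The next lemma is a reformulation of \cite[Lemma A.1]{SS}; see Appendix \ref{A:collar}. It covers one-sided hypersurfaces as well, so they need no further treatment.

\begin{lemma}\label{lem:collar}
Given a non-monotonic minimal hypersurface in $(M,g)$, there is a local isometry from an oscillating collar to $M$ that maps $\Sigma_0$ onto the hypersurface and embeds $\{t>0\}$ in its complement.
\end{lemma}

\begin{lemma}\label{lem:stable}
Every closed connected embedded hypersurface in the interior of a collar is two-sided. For each $\Lambda$ there is $\eta>0$ such that every connected stable minimal hypersurface in $\Sigma\times(-\eta,\eta)$ of area at most $\Lambda$ is a leaf.
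\end{lemma}

\begin{proof}
Every loop can be homotoped into $\Sigma_\tau$, so it has zero mod $2$ intersection number with the hypersurface. The hypersurface therefore separates, and is two-sided.

Now let $\Gamma_j\subset\Sigma\times(-1/j,1/j)$ be connected, stable and of area at most $\Lambda$. By the curvature estimates of \cite{ScS}, $\Gamma_j$ converges smoothly to $\Sigma_0$, possibly with multiplicity. For large $j$ the projection $\Gamma_j\to\Sigma$ is thus a covering. Its sheets are ordered by $t$ and $\Gamma_j$ is connected, so there is only one sheet. By (C2), $\Gamma_j$ is a leaf.
\end{proof}

We call $U=\Sigma\times[a,b]$, with $[a,b]\subset(-\tau,\tau)$, a \emph{Song slab} if $f'(a)=f'(b)=0$, $f'>0$ immediately to the right of $a$, and $f'<0$ immediately to the left of $b$. Its boundary is then minimal and contracting. For such a slab we always write
\begin{equation}\label{eq:Adelta}
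A=\max\{f(a),f(b)\},\qquad \delta=\max_{[a,b]}f-A .
\end{equation}

\subsection{Min-max theory}
Let $K^{n+1}$ be a compact connected Riemannian manifold with boundary. The space of relative mod $2$ boundaries in $K$, with the flat topology, is weakly homotopy equivalent to $\RP^\infty$. Let $\lambda$ generate its first mod $2$ cohomology group. A continuous map $\Phi$ from a finite complex into this space is a \emph{$p$-sweepout} if $\Phi^*\lambda^p\ne0$. It has \emph{no concentration of mass} if the mass of $\Phi(x)$ in a ball of radius $\rho$ tends to $0$ with $\rho$, uniformly in $x$ and in the ball. The width $\omega_p(K)$ is the infimum of $\sup_x\mathbf M(\Phi(x))$ over all $p$-sweepouts with no concentration of mass; see \cite{LMN}.

We use one standard source of sweepouts. Let $P\mapsto\Omega_P$ be an $L^1$-continuous map from $S^p$ to the sets of finite perimeter in $K$, with
\begin{equation}\label{eq:odd}
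\Omega_{-P}=K\setminus\Omega_P\quad\text{up to a null set.}
\end{equation}
Then $[P]\mapsto\partial\Omega_P$ is a $p$-sweepout defined on $\RP^p$, because it sends the generator of $\pi_1(\RP^p)$ to a noncontractible loop.

If $U$ is compact with nonempty boundary, let $\cC(U)$ be $U$ with the product cylinder $\partial U\times[0,\infty)$ attached. Song's \emph{cylindrical widths} are
\[
\tw_p(U)=\lim_{i\to\infty}\omega_p(K_i),
\]
where $\{K_i\}$ is any exhaustion of $\cC(U)$ by compact domains.

\begin{theorem}[{Song \cite[Section 2]{So}}]\label{thm:song}
Let $U^{n+1}$ be compact and connected, with nonempty contracting minimal boundary and $3\le n+1\le7$. Let $A$ be the largest area of a boundary component. For every $p\ge1$ we have $\tw_p(U)\ge pA$. Moreover, there are disjoint connected minimal hypersurfaces $\Gamma_1,\dots,\Gamma_l$ in the interior of $U$ and positive integers $m_i$ such that
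\[
\tw_p(U)=\sum_{i=1}^l m_i\area(\Gamma_i).
\]
\end{theorem}

Such a $U$ is a \emph{weak core} if no minimal hypersurface in its interior is contracting on a side. We need two results from \cite{SS}, which we number as in the arXiv version.

\begin{theorem}[{Stevens--Sun \cite[Theorems 1.4 and 4.5]{SS}}]\label{thm:SS}
Let $3\le n+1\le7$.
\begin{enumerate}
\item If the connected minimal hypersurfaces of a closed manifold $(M^{n+1},g)$ have bounded area, then the non-monotonic ones form a Cantor set. In particular, at least one exists.
\item A weak core of dimension $n+1$ contains connected minimal hypersurfaces of arbitrarily large area.
\end{enumerate}
\end{theorem}

\section{Minimal hypersurfaces in a thin slab}\label{S:thin}

Fix a collar and a number $\Lambda$. In this section, all constants, including those implicit in $O(\cdot)$, depend only on these data. Let $\Gamma\subset\Sigma\times(-\tau/2,\tau/2)$ be a connected minimal hypersurface with $\area(\Gamma)\le\Lambda$, and put
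\[
[t_-,t_+]=t(\Gamma),\qquad h=t_+-t_-,\qquad \sigma=\max_{[t_-,t_+]}|f'|.
\]

\begin{proposition}\label{prop:quant}
There are $h_0\in(0,1)$ and $C$ with the following property. If $h\le h_0$, then there are a critical point $t_*\in[t_-,t_+]$ of $f$ and an integer $q\ge1$ such that
\[
h^{2n-1}\le C\sigma\qquad\text{and}\qquad |\area(\Gamma)-qf(t_*)|\le Ch\sigma .
\]
\end{proposition}

If $h=0$, then $\Gamma$ is a minimal leaf and there is nothing to prove, so we assume $h>0$. Comparing mean curvatures at the lowest and highest points of $\Gamma$ gives $f'(t_-)\ge0\ge f'(t_+)$. Hence $f$ has a critical point $t_*\in[t_-,t_+]$, which we fix.

\subsection{Tilt and height}
Let $\nu=\phi^{-1}\partial_t$, let $\theta\in[0,\pi/2]$ be the angle between $\nu$ and the normal line of $\Gamma$, and set
\[
E=\int_\Gamma\sin^2\theta .
\]
Suppose that $X$ is a vector field for which $B=\frac12\cL_Xg$ has no mixed terms, meaning that $B(\nu,e)=0$ whenever $e$ is tangent to a leaf. A unit normal of $\Gamma$ has the form $\mathbf n=\cos\theta\,\nu+\sin\theta\,e$, with $e$ a unit vector tangent to the leaf. Therefore
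\begin{equation}\label{eq:trace}
\Div_\Gamma X-\Div_{\Sigma_t}X=B(\nu,\nu)-B(\mathbf n,\mathbf n)=\bigl(B(\nu,\nu)-B(e,e)\bigr)\sin^2\theta .
\end{equation}
The error is quadratic in the tilt. Since $g$ has no mixed terms, \eqref{eq:trace} applies to $X=\partial_t$, and also to any vector field on $\Sigma$ extended independently of $t$.

\begin{lemma}\label{lem:tilt}
If $h_0$ is small enough, then $E\le Ch\sigma$ and $h^{2n}\le CE$.
\end{lemma}

\begin{proof}
By (C1), $\Div_{\Sigma_t}\partial_t=f'w$. Also $\langle\nabla^\Gamma t,\partial_t\rangle=\sin^2\theta$. Minimality and \eqref{eq:trace} give
\[
0=\int_\Gamma\Div_\Gamma\bigl((t-t_-)\partial_t\bigr)=E+\int_\Gamma(t-t_-)\bigl(f'w+O(\sin^2\theta)\bigr).
\]
Thus $E\le Ch\sigma+ChE$, and the first inequality follows for small $h_0$.

For the second, embed the collar isometrically in a Euclidean space. There $\Gamma$ has uniformly bounded mean curvature. Since $\Gamma$ is connected, it meets every level $s\in[t_-,t_+]$, so the monotonicity formula gives
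\begin{equation}\label{eq:mono}
\area\bigl(\Gamma\cap\{|t-s|<\rho\}\bigr)\ge c\rho^n\qquad(0<\rho\le1).
\end{equation}
The Michael--Simon inequality \cite{MS} gives $\|\psi\|_{L^{n/(n-1)}}\le C\int_\Gamma(|\nabla^\Gamma\psi|+|\psi|)$. By H\"older's inequality, there is a constant $a_0>0$ such that the last term can be absorbed whenever $\area(\{\psi\ne0\})\le a_0$.

Divide $[t_-,t_+]$ into $\lceil\Lambda/a_0\rceil$ equal intervals. The interior $I$ of one of them satisfies $\area(\Gamma\cap\{t\in I\})\le a_0$. Take $\psi=\zeta(t)$, where $\zeta$ is supported in $I$, equals $1$ on the middle third of $I$, and satisfies $|\zeta'|\le C/h$. Using \eqref{eq:mono} and $|\nabla^\Gamma t|\le C\sin\theta$, we obtain
\[
ch^{n-1}\le\|\psi\|_{L^{n/(n-1)}}\le\frac Ch\int_\Gamma\sin\theta\le\frac Ch(\Lambda E)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Counting sheets}
The number of points of $\Gamma$ above $x\in\Sigma$ need not be constant, because $\Gamma$ may have many necks. The following lemma, proved in Appendix \ref{A:int}, will show that its average is nevertheless very close to an integer. Here $\Delta$ is the Laplacian of $g_0$.

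\begin{lemma}\label{lem:int}
Let $N\in L^1(\Sigma)$ be integer valued, and suppose that
\[
\Bigl|\int_\Sigma N\,\Delta u\,d\mu_0\Bigr|\le\varepsilon\|u\|_{C^2}\qquad\text{for all }u\in C^\infty(\Sigma).
\]
Then the average $\overline N$ is within $C\varepsilon$ of an integer, where $C$ depends only on $(\Sigma,g_0)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:quant}]
The first inequality follows from Lemma \ref{lem:tilt}. For the second, let $N(x)$ be the number of $t$ with $(x,t)\in\Gamma$. The projection $\Gamma\to(\Sigma,\mu_0)$ has Jacobian $J_t^{-1}\cos\theta$, and $0\le1-\cos\theta\le\sin^2\theta$. By the area formula and Lemma \ref{lem:tilt}, every continuous function $\psi$ on $\Sigma$ satisfies
\begin{equation}\label{eq:areaformula}
\int_\Sigma N\psi\,d\mu_0=\int_\Gamma\psi J_t^{-1}\cos\theta=\int_\Gamma\psi J_t^{-1}+O(h\sigma\|\psi\|_{C^0}).
\end{equation}
Integrating (C1) from $t_*$ gives
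\begin{equation}\label{eq:J}
\|J_t/J_{t_*}-1\|_{C^1(\Sigma)}\le Ch\sigma\qquad\text{for }t\in[t_-,t_+].
\end{equation}

Given $u\in C^\infty(\Sigma)$, consider the $t$-independent vector field $Y=J_{t_*}^{-1}\nabla^{g_0}u$. By \eqref{eq:J}, along $\Gamma$ we have
\[
\Div_{\Sigma_t}Y=J_t^{-1}\Div_{g_0}(J_tY)=J_t^{-1}\Delta u+O(h\sigma\|u\|_{C^2}).
\]
Also $|\cL_Yg|\le C\|u\|_{C^2}$ and $\int_\Gamma\Div_\Gamma Y=0$. Combining \eqref{eq:trace}, Lemma \ref{lem:tilt} and \eqref{eq:areaformula}, we get
\begin{equation}\label{eq:horizontal}
\Bigl|\int_\Sigma N\,\Delta u\,d\mu_0\Bigr|\le Ch\sigma\|u\|_{C^2}.
\end{equation}
By Lemma \ref{lem:int}, $\overline N=q+O(h\sigma)$ for an integer $q$.

The $\mu_0$-average of $J_{t_*}$ is $f(t_*)/f(0)$, so we can solve $\Delta u=J_{t_*}-f(t_*)/f(0)$ with $\|u\|_{C^2}\le C$. Using first \eqref{eq:J} and \eqref{eq:areaformula}, and then \eqref{eq:horizontal}, we find
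\[
\area(\Gamma)=\int_\Sigma NJ_{t_*}\,d\mu_0+O(h\sigma)=\overline Nf(t_*)+O(h\sigma)=qf(t_*)+O(h\sigma).
\]
Finally, $\area(\Gamma)\ge c$ by \eqref{eq:mono}, and $\sigma\le C$. So $q\ge1$ if $h_0$ is small.
\end{proof}

\section{Widths of a slab}\label{S:width}

Song's general estimate \cite{So} is $\tw_p\le pA+Cp^{1/(n+1)}$. We need a remainder that tends to zero when $p$ is comparable to $1/\delta$ and $\delta\to0$.

\begin{proposition}\label{prop:width}
For each collar there is a constant $C$ such that every Song slab $U$ in the collar, with $A$ and $\delta$ as in \eqref{eq:Adelta}, satisfies
\[
\tw_p(U)\le pA+2\delta p^{5/6}+Cp^{-1/6}\qquad\text{for all }p\ge1 .
\]
\end{proposition}

\begin{proof}
Constants in this proof depend only on the collar. Identify $\cC(U)$ with $\Sigma\times\R$, where the metric is $dt^2+g_a$ for $t<a$ and $dt^2+g_b$ for $t>b$. This metric is uniformly equivalent to $dt^2+g_0$. A leaf $\Sigma_t$ has area at most $A+\delta$ if $t\in[a,b]$, and at most $A$ otherwise. Recall that $[a,b]\subset(-1,1)$.

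It suffices to prove the bound for $\omega_p(K)$, where $K=\Sigma\times[-R,R]$ and $R>2$ is arbitrary. Let $S^p$ be the unit sphere in the space of real polynomials $P(t)$ of degree at most $p$.

\smallskip
\textbf{Step 1: the filling.} Fix a smooth triangulation of $\Sigma$. Send its vertices to points in general position in $\R^n$, and extend affinely over each simplex. This gives a continuous map $F:\Sigma\to\R^n$ that is bi-Lipschitz on each simplex.

The polynomials on $\R^{n+1}$ of degree at most $\lceil p^{1/(n+1)}\rceil$ in each variable form a space of dimension at least $p+1$. Hence there is an injective linear map $P\mapsto Q_P$ into the polynomials on $\R^{n+1}$ of total degree at most $d$, where $1\le d\le Cp^{1/3}$. Put
\[
G_P(x,t)=Q_P(F(x),t),\qquad Z_P=\{G_P=0\}\cap(\Sigma\times[-2,2]).
\]
By Crofton's formula, the zero set of a nonzero polynomial of degree at most $d$ has $\cH^n$-measure at most $Cd\rho^n$ in any Euclidean ball of radius $\rho$. Applying this on each simplex gives
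\begin{equation}\label{eq:crofton}
\cH^n(Z_P\cap B_\rho)\le Cd\rho^n\qquad\text{for every ball }B_\rho\subset\cC(U).
\end{equation}

\smallskip
\textbf{Step 2: the hole.} Fix $x_0\in\Sigma$ and let $r_0=\diam(\Sigma,g_0)+1$. For $0\le r\le r_0$, let $D_r$ be the open $g_0$-ball of radius $r$ about $x_0$, and let
\[
W_r=D_r\times(-2,2).
\]
Thus $W_0$ is empty and $D_{r_0}=\Sigma$. There is $c>0$ such that $D_r\times\{t\}$ has area at least $cr^n$ for all $r$ and $t$. In particular, $cr^n\le A$.

The set $\partial D_r$ lies in the image of a sphere of radius $r$ under $\exp_{x_0}$, which is Lipschitz on the ball of radius $r_0$. So $\cH^n(\partial W_r)\le Cr^{n-1}$. For $r>0$ we can cover $W_r$ by at most $C/r$ balls of radius $Cr$. With \eqref{eq:crofton}, this gives
\begin{equation}\label{eq:cost}
\cH^n(\partial W_r)+\cH^n(Z_P\cap W_r)\le Cd\,r^{n-1}.
\end{equation}

Fix a continuous function $\chi:\mathbb C\to[0,1]$ that equals $1$ for $|z|\le1$ and vanishes for $|z|\ge2$. Summing over the complex roots of $P$ with multiplicity, define
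\[
\kappa(P)=\sum_{P(z)=0}\chi(z).
\]
This function is even, and it is continuous on $S^p$ by Hurwitz's theorem. Let $k=p^{5/6}$, and set
\[
r=r(P)=r_0\min\bigl\{1,\max\{0,\kappa(P)/k-1\}\bigr\}.
\]
So the hole is closed when $\kappa\le k$ and fully open when $\kappa\ge2k$. Define
\[
\Omega_P=\bigl(\{(x,t)\in K:P(t)>0\}\setminus W_r\bigr)\cup\bigl(\{G_P>0\}\cap W_r\bigr).
\]
Its topological boundary in $K$ is contained in
\begin{equation}\label{eq:bdry}
\bigl(\{P(t)=0\}\setminus W_r\bigr)\ \cup\ \partial W_r\ \cup\ (Z_P\cap W_r).
\end{equation}

The zero sets of $P$ and $G_P$ have zero volume, and the volume of $W_r$ is continuous in $r$. Hence $P\mapsto\Omega_P$ is $L^1$-continuous and satisfies \eqref{eq:odd}. In a ball of radius $\rho\le1$, the set \eqref{eq:bdry} has measure at most $C(p+d)\rho^n+C\rho$, where the last term accounts for $\partial D_r\times[-2,2]$. Thus $[P]\mapsto\partial\Omega_P$ is a $p$-sweepout with no concentration of mass.

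\smallskip
\textbf{Step 3: the mass.} We estimate the first set in \eqref{eq:bdry} root by root. Non-real roots contribute nothing.
\begin{itemize}
\item A root with $|z|\ge2$ contributes at most $A$.
\item A root with $|z|<2$ contributes at most $A-cr^n$, plus $\delta$ if it lies in $[a,b]$. There are at least $\kappa$ roots with $|z|<2$, and at most $\kappa$ roots in $[a,b]$.
\end{itemize}
If $\kappa\ge2k$, then $D_r=\Sigma$ and the roots with $|z|<2$ contribute nothing, so the terms $\delta$ can be omitted. In all cases, therefore, these terms add up to at most $2k\delta$. Moreover, $\kappa>k$ whenever $r>0$. Together with \eqref{eq:cost}, this yields
\[
\mathbf M(\partial\Omega_P)\le pA+2k\delta-ckr^n+Cd\,r^{n-1}.
\]
The sum of the last two terms is positive only if $r\le Cd/k$. Since $n\ge2$, it is at most
\[
Cd^nk^{1-n}\le Cp^{(5-3n)/6}\le Cp^{-1/6}.\qedhere
\]
\end{proof}

\section{Non-monotonic case}\label{S:nm}

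\subsection{Choosing the slab}
Fix an oscillating collar. The numerical exponents below are chosen for convenience and are not optimal.

\begin{lemma}\label{lem:gap}
For all sufficiently small $s>0$, every open interval of length $s$ contains an open interval of length $s^{1.02}$ that contains no critical value of $f$.
\end{lemma}

\begin{proof}
Let $\ell=s^{1/99}$, and divide $[-\tau,\tau]$ into at most $C/\ell$ intervals of length at most $\ell$. Suppose that one of them contains at least $100$ critical points. By Rolle's theorem, each of $f',\dots,f^{(100)}$ vanishes somewhere in it, so its image under $f$ has length at most $C\ell^{101}$. Each of the other intervals contributes fewer than $100$ critical values.

The critical values are therefore covered by at most $C/\ell$ closed intervals, some of them points, of total length at most $C\ell^{100}\le s/2$. Removing these from an interval of length $s$ leaves a component of length at least $cs\ell\ge s^{1.02}$.
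\end{proof}

\begin{lemma}\label{lem:slab}
There is a constant $C_0$, depending only on $f$, such that for every $\eta\in(0,\tau)$ one of the following holds.
\begin{enumerate}
\item There is a Song slab with $[a,b]\subset(0,\eta)$ for which the critical points of $f$ in $(a,b)$ form a closed interval, possibly a point.
\item There are Song slabs with $[a,b]\subset(0,\eta)$ and arbitrarily small $\delta>0$ such that every critical point $t_*\in(a,b)$ satisfies
\begin{gather}
A+\delta^{1.03}\le f(t_*)\le A+\delta,\label{eq:gap}\\
|f'(t)|\le C_0\bigl(\delta^{0.99}+|t-t_*|^{99}\bigr)\qquad\text{for all }t\in[-\tau,\tau].\label{eq:flat}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $0<u_1<u_2<u_3<u_4<\eta$ at which $f'$ has the signs $-,+,-,+$. Let $v$ be a maximum point of $f$ on $[u_2,u_3]$, and put $m=f(v)$. Then $m>\max\{f(u_2),f(u_3)\}$. Below, $y$ always denotes a regular value of $f$ strictly between these two numbers.

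Let $I_y=(\alpha,\beta)\subset(u_2,u_3)$ be the component of $\{f>y\}$ that contains $v$. Then $f'(\alpha)>0>f'(\beta)$. Let $a$ be the largest critical point below $\alpha$, and let $b$ be the smallest critical point above $\beta$. We have $u_1<a<b<u_4$, and $U_y=\Sigma\times[a,b]$ is a Song slab with
\[
A<y<m=A+\delta .
\]
Every critical point in $(a,b)$ lies in $I_y$.

Suppose that, for some $y$, all critical points in $I_y$ have value $m$. The minimum of $f$ between any two of them is attained at a critical point, so $f$ is constant between them. This gives (1).

From now on, suppose that every $I_y$ contains a critical point with value less than $m$. We show that (2) holds.

\smallskip
\emph{We have $\delta\to0$ as $y\to m$.} Fix $y_1$ and a critical point $t_1\in I_{y_1}$ with $f(t_1)<m$. If $y>f(t_1)$, then $t_1\notin I_y$, and so $t_1\notin(a,b)$. One of $a,b$ then lies in the closed interval between $v$ and $t_1$, which is contained in $I_{y_1}$. Hence $A>y_1$.

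\smallskip
\emph{Proof of \eqref{eq:flat}.} Letting $y\to m$, we find infinitely many critical points that accumulate at a point $v'$. This point satisfies $f(v')=m$ and lies in every $I_y$. By Rolle's theorem, all derivatives of $f$ vanish at $v'$. With $L=1+\max|f^{(100)}|$, it follows that $|f(t)-m|\le L|t-v'|^{100}$.

Since $f=y$ at the endpoints of $I_y$, the length of $I_y$ is at least
\[
\ell=\bigl((m-y)/L\bigr)^{1/100},\qquad\text{and}\qquad \ell\le\delta^{1/100}.
\]
So any $t_*\in I_y$ lies in an interval of length $\ell$ on which $|f-m|\le L\ell^{100}$. On that interval, the degree $99$ Taylor polynomial of $f-m$ at $t_*$ is bounded by $2L\ell^{100}$. By scaling and the equivalence of norms on polynomials, $|f^{(j)}(t_*)|\le C\ell^{100-j}$ for $1\le j\le99$. Taylor's formula now gives
\[
|f'(t)|\le C\sum_{j=1}^{100}\ell^{100-j}|t-t_*|^{j-1}\le C_0\bigl(\delta^{0.99}+|t-t_*|^{99}\bigr).
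\]

\smallskip
\emph{Proof of \eqref{eq:gap}.} For small $s$, let $y$ be the midpoint of the interval that Lemma \ref{lem:gap} provides inside $(m-s,m)$. Since $A$ is a critical value below $y$, the number $\gamma=y-A$ is at least $s^{1.02}/2$. Hence
\[
\delta\le s+\gamma\le C\gamma^{1/1.02}.
\]
As $s\to0$ we have $\delta\to0$, so eventually $\gamma\ge\delta^{1.03}$. Every critical point in $(a,b)$ has value in $(y,m]$, which proves \eqref{eq:gap}.
\end{proof}

\begin{proposition}\label{prop:large}
In an oscillating collar, $\Sigma\times(0,\eta)$ contains connected minimal hypersurfaces of arbitrarily large area, for every $\eta\in(0,\tau)$.
\end{proposition}

\begin{proof}
Suppose that all of them have area at most $\Lambda$. This remains true when $\eta$ is decreased. We may therefore assume that $\eta\le\min\{h_0,\tau/2\}$, that Lemma \ref{lem:stable} applies, and that $\eta$ satisfies one more smallness condition stated below. All constants depend only on the collar and $\Lambda$. We consider the two cases of Lemma \ref{lem:slab}.

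\smallskip
\textbf{Case 1.} Let $U$ be the slab in (1), and let $[v_-,v_+]$ be the set of critical points in $(a,b)$. Then $f'>0$ on $(a,v_-)$ and $f'<0$ on $(v_+,b)$.

Suppose that a connected minimal hypersurface in the interior of $U$ is contracting on a side. It is stable by Remark \ref{rmk:mp}, so by Lemma \ref{lem:stable} it is a leaf $\Sigma_t$ with $t\in[v_-,v_+]$. On both sides of this leaf, the mean curvature vectors of the nearby leaves vanish or point away from it. This contradicts Remark \ref{rmk:mp}. Hence $U$ is a weak core, and Theorem \ref{thm:SS}(2) contradicts the area bound.

\smallskip
\textbf{Case 2.} Let $U$ be a slab as in (2), with $\delta$ small. Let $\Gamma$ be any connected minimal hypersurface in its interior, and take $h,\sigma,t_*,q$ from Proposition \ref{prop:quant}. Then $t_*\in(a,b)$ and $h\le\eta$. Since $2n-1\le11$, we have $h^{11}\le C\sigma$. By \eqref{eq:flat},
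\[
\sigma\le C_0(\delta^{0.99}+h^{99})\le C_0\delta^{0.99}+C_1\eta^{88}\sigma .
\]
Our last condition on $\eta$ is $C_1\eta^{88}\le1/2$. It gives
\[
\sigma\le C\delta^{0.99},\qquad h\le C\delta^{0.09},\qquad |\area(\Gamma)-qf(t_*)|\le Ch\sigma\le C\delta^{1.08}.
\]
For small $\delta$, it follows from \eqref{eq:gap} and $q\ge1$ that
\begin{equation}\label{eq:window}
q\bigl(A+\tfrac12\delta^{1.03}\bigr)\le\area(\Gamma)\le q(A+2\delta).
\end{equation}

Now take $p=\lfloor A/(2\delta)\rfloor$. This is comparable to $1/\delta$, because $A$ lies between $\min f>0$ and $\max f$. Apply \eqref{eq:window} to each hypersurface $\Gamma_i$ given by Theorem \ref{thm:song}, with corresponding integer $q_i$. The integer $S=\sum_i m_iq_i$ satisfies
\[
S\bigl(A+\tfrac12\delta^{1.03}\bigr)\le\tw_p(U)\le S(A+2\delta).
\]
Since $(p-1)(A+2\delta)<pA\le\tw_p(U)$, we must have $S\ge p$. Therefore
\[
\tw_p(U)-pA\ge\tfrac12p\,\delta^{1.03}\ge c\,\delta^{0.03}.
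\]
On the other hand, Proposition \ref{prop:width} gives
\[
\tw_p(U)-pA\le2\delta p^{5/6}+Cp^{-1/6}\le C\delta^{1/6}.
\]
These two inequalities are incompatible for small $\delta$.
\end{proof}

\subsection{Proof of the main theorems}
For the statement about the index, we use the surgery theorem of Chodosh--Ketover--Maximo.

\begin{theorem}[{\cite[Theorem 1.17 and Corollary 1.19]{CKM}}]\label{thm:CKM}
Let $\Gamma_j$ be connected minimal surfaces of bounded index in a closed three-manifold. A subsequence converges, away from a finite set $\mathcal B$, to a minimal lamination that extends smoothly across $\mathcal B$. For every small $\varepsilon>0$ and large $j$, there are closed embedded surfaces $\widetilde\Gamma_j$ that agree with $\Gamma_j$ outside $B_\varepsilon(\mathcal B)$, have a uniformly bounded number of components, and converge locally smoothly to the extended lamination.
\end{theorem}

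\begin{proof}[Proof of Theorem \ref{thm:local}]
Take the collar given by Lemma \ref{lem:collar}. By Proposition \ref{prop:large}, for large $j$ there is a connected minimal hypersurface $\Gamma_j$ in $\{0<t<1/j\}$ with $\area(\Gamma_j)>j$. It is two-sided by Lemma \ref{lem:stable}, and it embeds in $M\setminus\Sigma$. This proves (1).

Every subsequential limit of $|\Gamma_j|/\area(\Gamma_j)$ is a stationary $n$-varifold of mass one supported in $\Sigma$. By the constancy theorem \cite[\S41]{Si}, it equals $|\Sigma|/\area(\Sigma)$. This limit has full support in $\Sigma$, so the Hausdorff convergence follows as well. This proves (2).

For (3), extend the collar to a closed three-manifold, and suppose that the indices are bounded along a subsequence. The lamination in Theorem \ref{thm:CKM} is $\Sigma_0$. As in the proof of Lemma \ref{lem:stable}, each component of $\widetilde\Gamma_j$ is a single graph converging to $\Sigma_0$. Hence $\area(\Gamma_j\setminus B_\varepsilon(\mathcal B))$ is bounded. But for small $\varepsilon$ and large $j$, the varifold convergence, applied in the collar, shows that this is at least half of $\area(\Gamma_j)$. This contradicts (1).
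\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the connected minimal hypersurfaces of $(M,g)$ have bounded area. By Theorem \ref{thm:SS}(1), one of them is non-monotonic. Theorem \ref{thm:local} then gives connected minimal hypersurfaces with areas tending to infinity, a contradiction.
\end{proof}

\section{Applications to special manifolds}\label{S:app}

\begin{proof}[Proof of Corollary \ref{cor:psc}]
By \cite[Theorem 1.3]{CKM}, connected minimal surfaces of bounded index in a closed three-manifold of positive scalar curvature have bounded area. So the indices of the surfaces given by Theorem \ref{thm:main} tend to infinity along with their areas.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:example}]
The slices in the Cantor set are non-monotonic by \cite[Proposition B.1]{SS}. Apply Theorem \ref{thm:local} to each of them.
\end{proof}

\appendix

\section{Collar lemma}\label{A:collar}

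\begin{proof}[Proof of Lemma \ref{lem:collar}]
We follow \cite[Lemma A.1]{SS}. If the hypersurface is one-sided, pass to the double cover of a tubular neighborhood in which it becomes two-sided. The covering map is injective on each open side. We may thus assume that the hypersurface, which we call $\Sigma$, is two-sided.

Let $\varphi>0$ be a first eigenfunction of its Jacobi operator, with eigenvalue $\lambda_1$. The normal graph of $t\varphi$ has mean curvature $t\lambda_1\varphi+O(t^2)$. If $\lambda_1\ne0$, these graphs would show that $\Sigma$ is monotonic. So $\lambda_1=0$, and the Jacobi operator is invertible on the orthogonal complement of $\varphi$.

Apply the implicit function theorem in $C^{2,\alpha}$ to the component of the mean curvature orthogonal to $\varphi$. It gives functions $u_t=t\varphi+O(t^2)$ whose normal graphs have mean curvature $\xi(t)\varphi$ for some function $\xi$. By elliptic regularity, $u_t$ is smooth in $(x,t)$ and $\xi$ is smooth. By the uniqueness part of the theorem, every sufficiently small minimal graph is one of these, which gives (C2).

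For small $|t|$ we have $\partial_tu_t>0$, so the graphs foliate a neighborhood of $\Sigma$. Identify the leaves by the flow of $\nabla t/|\nabla t|^2$. The metric then takes the form $\phi^2dt^2+g_t$, and $H_{\Sigma_t}=\xi(t)\psi$ for a smooth positive function $\psi$. Consequently
\[
\partial_t\log J_t=\xi(t)\phi\psi,\qquad f'(t)=\xi(t)\int_\Sigma\phi\psi\,d\mu_t .
\]
This gives (C1), with $w=\phi\psi/\int_\Sigma\phi\psi\,d\mu_t$.

Since $\Sigma$ is non-monotonic, for every $\eta$ the function $f$ fails to be monotone on $[0,\eta]$ or on $[-\eta,0]$. One of the two sides must fail for all $\eta$. After replacing $t$ by $-t$ if necessary, the collar is oscillating.
\end{proof}

\section{Integrality lemma}\label{A:int}

We use the Calder\'on--Zygmund theorem in the following form \cite[Chapters I and VI]{St}. A pseudodifferential operator $T$ on $\Sigma$ with symbol of class $S^0_{1,0}$ satisfies
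\begin{equation}\label{eq:weak}
\mu_0\{|Te|>\lambda\}\le C\|e\|_{L^1}/\lambda\qquad(\lambda>0),
\end{equation}
and $C$ is uniform over bounded families of such operators. If $T$ also has a smooth kernel, then \eqref{eq:weak} holds for a finite signed measure $e$, with the total variation in place of the $L^1$ norm. To see this, approximate $e$ weakly by smooth functions of no larger norm; their images under $T$ converge uniformly.

\begin{proof}[Proof of Lemma \ref{lem:int}]
Choose finitely many scalar differential operators $D_i$ of order at most two such that $\max_i\|D_iu\|_{C^0}$ is equivalent to $\|u\|_{C^2}$. By the Hahn--Banach and Riesz theorems, there are signed measures $e_i$ with
\[
\int_\Sigma N\Delta u\,d\mu_0=\sum_i\int_\Sigma D_iu\,de_i,\qquad\sum_i|e_i|(\Sigma)\le C\varepsilon .
\]
Let $G$ be the Green operator, so that $\Delta G\psi=\psi-\overline\psi$. It is a pseudodifferential operator of order $-2$. Taking $u=G\psi$ shows that, as distributions,
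\[
N-\overline N=\sum_iT_ie_i,\qquad\text{where }T_i=(D_iG)^*\text{ has order }0.
\]

Let $S_s$, $0<s\le1$, be Friedrichs mollifiers on $\Sigma$. They have smooth kernels, form a bounded family in the class $S^0_{1,0}$, and converge strongly to the identity on $L^1$ as $s\to0$. Applying \eqref{eq:weak} to the operators $S_sT_i$ gives $\mu_0\{|S_s(N-\overline N)|>\lambda\}\le C\varepsilon/\lambda$. Letting $s\to0$, we obtain
\[
\mu_0\{|N-\overline N|>\lambda\}\le C\varepsilon/\lambda .
\]
If $\lambda<\operatorname{dist}(\overline N,\Z)$, then the left side equals $\mu_0(\Sigma)$, because $N$ is integer valued. Hence $\operatorname{dist}(\overline N,\Z)\le C\varepsilon/\mu_0(\Sigma)$.
\end{proof}

\begin{thebibliography}{SWZ}

\bibitem[Al]{Al} W. K. Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. 44 (1986).

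\bibitem[CKM]{CKM} O. Chodosh, D. Ketover and D. Maximo, \emph{Minimal hypersurfaces with bounded index}, Invent. Math. 209 (2017); arXiv:1509.06724.

\bibitem[ChM]{ChM} O. Chodosh and C. Mantoulidis, \emph{Minimal hypersurfaces with arbitrarily large area}, Int. Math. Res. Not. (2021).

\bibitem[Gr]{Gr} M. Gromov, \emph{Dimension, non-linear spectra and width}, Lecture Notes in Math. 1317, Springer, 1988.

\bibitem[Gu]{Gu} L. Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. 18 (2009).

\bibitem[IMN]{IMN} K. Irie, F. C. Marques and A. Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. 187 (2018).

\bibitem[KMN]{KMN} D. Ketover, F. C. Marques and A. Neves, \emph{The catenoid estimate and its geometric applications}, J. Differential Geom. 115 (2020).

\bibitem[Li]{Li} Y. Li, \emph{On the existence of minimal hypersurfaces with arbitrarily large area and Morse index}, Geom. Topol. 26 (2022); arXiv:2001.07689.

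\bibitem[LMN]{LMN} Y. Liokumovich, F. C. Marques and A. Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. 187 (2018).

\bibitem[MN]{MN} F. C. Marques and A. Neves, \emph{Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. 209 (2017).

\bibitem[MS]{MS} J. H. Michael and L. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973).

\bibitem[Pi]{Pi} J. T. Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton University Press, 1981.

\bibitem[ScS]{ScS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).

\bibitem[Si]{Si} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem[So]{So} A. Song, \emph{Existence of infinitely many minimal hypersurfaces in closed manifolds}, Ann. of Math. 197 (2023), 859--895.

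\bibitem[SZ]{SZ} A. Song and X. Zhou, \emph{Generic scarring for minimal hypersurfaces along stable hypersurfaces}, Geom. Funct. Anal. 31 (2021); arXiv:2006.03038.

\bibitem[St]{St} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

\bibitem[SS]{SS} J. Stevens and A. Sun, \emph{Existence of minimal hypersurfaces with arbitrarily large area and possible obstructions}, J. Funct. Anal. (2024); arXiv:2112.02389.

\bibitem[SWZ]{SWZ} A. Sun, Z. Wang and X. Zhou, \emph{Multiplicity one for min-max theory in compact manifolds with boundary and its applications}, Calc. Var. Partial Differential Equations (2024); arXiv:2011.04136.

\bibitem[WZ]{WZ} Z. Wang and X. Zhou, \emph{Min-max minimal hypersurfaces with higher multiplicity}, J. Differential Geom.

\bibitem[Yo]{Yo} Y. Yomdin, \emph{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. 264 (1983).

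\bibitem[Zh]{Zh} X. Zhou, \emph{On the multiplicity one conjecture in min-max theory}, Ann. of Math. 192 (2020).

\end{thebibliography}

\end{document}
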